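\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\aleq}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Wave maps on curved $(3+1)$-spacetimes]{On wave systems with antisymmetric potential on curved $(3+1)$-dimensional spacetimes and critical well-posedness for wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
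We prove a priori estimates at the scaling-critical regularity for wave maps from a curved spacetime of dimension $3+1$ into any closed manifold, written as a system
\[
\partial_\alpha(G^{\alpha\beta}\partial_\beta u)=G^{\alpha\beta}\Omega_\alpha\partial_\beta u
\]
with antisymmetric potential $\Omega$. It follows that the Cauchy problem in $H^{3/2}\times H^{1/2}$ is locally well-posed on every smooth spacetime. It is globally well-posed for small data on small, spatially compactly supported perturbations of Minkowski space. Uniqueness holds without auxiliary spacetime norms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Rivi\`ere \cite{Riv} discovered that an elliptic system $\Delta u=\Omega\cdot\nabla u$ with antisymmetric $\Omega$ behaves better than its growth suggests, because an orthogonal change of gauge improves the potential. Reyes Farina and Schikorra \cite{RS} carried this principle over to wave systems on Minkowski space $\R^{1+d}$. There the gauge makes the potential quadratic in $\partial u$, and the rotated derivative of $u$ is then controlled by $L^2_t$ Strichartz estimates. This requires $d\geq4$.

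We use the same principle for wave maps on a \emph{curved} spacetime with $d=3$. Let $\N\subset\R^n$ be a smooth closed submanifold with second fundamental form $\II$, and let $\pi(y)$ be the orthogonal projection onto $T_y\N$. For a Lorentzian metric $g$ put $G=|\det g|^{1/2}g^{-1}$. The Minkowski metric gives $G_0=\operatorname{diag}(1,-1,-1,-1)$. A map $u$ into $\N$ is a wave map if
\begin{equation}\label{eq:wm}
\partial_\alpha(G^{\alpha\beta}\partial_\beta u)=G^{\alpha\beta}\Omega_\alpha\partial_\beta u,
\qquad \Omega_\alpha:=[\partial_\alpha\pi(u),\pi(u)]=-\Omega_\alpha^T.
\end{equation}
The right-hand side equals $G^{\alpha\beta}\II(u)(\partial_\alpha u,\partial_\beta u)$. We call $u$ \emph{weak} if $\partial u\in L^2_{loc}$ and \eqref{eq:wm} holds in distributions. We call $u$ \emph{classical} if it is smooth and, on bounded time intervals, equal to a point $y_0\in\N$ outside a compact set. A \emph{Jacobi field} is a smooth tangent solution of the linearization of \eqref{eq:wm} with compact support in $x$. Scaling makes $\partial u\in\dot H^{1/2}(\R^3)$ the critical regularity.

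The main estimate concerns metrics that are admissible in the sense of Definition~\ref{def:adm}. These are the small, time-dependent perturbations of $G_0$ with compact support in space.

\begin{theorem}\label{th:main}
There is $\eps>0$, depending only on $\N$, with the following property. Let $G$ be admissible, let $I$ be an interval, and let $u$ be a classical wave map on $I\times\R^3$ with $\|\partial u(t_0)\|_{\dot H^{1/2}}\le\eps$ for some $t_0\in I$. Then for $\sigma\in[\frac12,\frac23]$
\begin{equation}\label{eq:main}
\|\partial u\|_{L^\infty_t\dot H^\sigma}+\|\partial u\|_{L^{2/\sigma}_tL^{2/(1-\sigma)}_x}\aleq\|\partial u(t_0)\|_{\dot H^\sigma},
\end{equation}
and every Jacobi field $v$ along $u$ satisfies
\begin{equation}\label{eq:jac}
\|(v,\partial_tv)\|_{L^\infty_t(\dot H^{1/2}\times\dot H^{-1/2})}\aleq\|(v,\partial_tv)(t_0)\|_{\dot H^{1/2}\times\dot H^{-1/2}}.
\end{equation}
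The constants do not depend on $I$.
\end{theorem}

The first consequence is a global result.

\begin{corollary}[Global well-posedness]\label{co:global}
There is $\eps>0$ such that the following holds for admissible $G$. Let $u_0:\R^3\to\N$ and $u_1\in T_{u_0}\N$. Assume that $(u_0-y_0,u_1)\in H^{3/2}\times H^{1/2}$ has compact support and that
\[
\|\nabla u_0\|_{\dot H^{1/2}}+\|u_1\|_{\dot H^{1/2}}\le\eps.
\]
Then there is exactly one weak wave map on $\R^{1+3}$ with $(u,\partial_tu)(0)=(u_0,u_1)$ and $\partial u\in C(\R;\dot H^{1/2})$. It satisfies \eqref{eq:main} with $\sigma=\frac12$, and it is smooth if the data are smooth. For every $T$, the map from data supported in a fixed compact set to $\partial u\in C([-T,T];\dot H^{1/2})$ is continuous.
\end{corollary}

On small scales every metric is admissible, so we also obtain a local result without any assumption on the spacetime. For $B_r=\{|x|<r\}$ define the scale-invariant norm
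\[
[f]_r:=\|f\|_{L^3(B_r)}+\Big(\int_{B_r}\int_{B_r}\frac{|f(x)-f(y)|^2}{|x-y|^4}\,dx\,dy\Big)^{1/2}.
\]

\begin{corollary}[Arbitrary spacetimes]\label{co:local}
Let $g$ be any smooth Lorentzian metric near $0\in\R^{1+3}$ with $G(0)=G_0$. There are $\eps=\eps(\N)>0$ and $r_0=r_0(g)>0$ such that the following holds for $r\le r_0$.
\begin{enumerate}
\item[(a)] Let $u_0:B_{8r}\to\N$ and $u_1\in T_{u_0}\N$ satisfy $[\nabla u_0]_{8r}+[u_1]_{8r}\le\eps$. Then there is a weak wave map on $[-r,r]\times B_{4r}$ with these data and $\partial u\in C_tH^{1/2}(B_{4r})$. It is smooth if the data are smooth.
\item[(b)] Let $T\le r$. Two weak wave maps on $[0,T]\times B_{8r}$ that have the same data and satisfy $\sup_t[\partial u(t)]_{8r}\le\eps$ coincide on $[0,T]\times B_r$.
\end{enumerate}
\end{corollary}

Near a point of any spacelike hypersurface one can choose coordinates in which the hypersurface is $\{t=0\}$ and $G(0)=G_0$. Moreover $[f]_r\to0$ as $r\to0$, uniformly for $f$ in a compact subset of $H^{1/2}_{loc}$. So Corollary~\ref{co:local} applies to data of any size in $H^{3/2}_{loc}\times H^{1/2}_{loc}$, and it gives local uniqueness among all solutions that are continuous in this space. It also shows that the local lifespan of a smooth solution is bounded below by the scale on which the critical norm concentrates.

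On Minkowski space the small data theory in $\dot H^{d/2}$ is due to Tao \cite{Tao} for spheres and to Tataru \cite{Tat} for general targets. See also \cite{KR,SS02,NSU} for high dimensions and \cite{Kri} for $d=3$. On curved backgrounds the critical regularity was reached by Lawrie \cite{Law} for small perturbations of $\R\times\R^4$, and by Lawrie, Oh and Shahshahani \cite{LOS} on $\R\times\mathbb H^d$ with $d\geq4$. Both works rely on Strichartz estimates that fail for $d=3$. D'Ancona and Zhang \cite{DZ} treat equivariant maps. Without symmetry and below dimension four, local well-posedness on curved backgrounds was known for $s>\frac d2$, by work of Geba for $d=3$ and of Gavrus, Jao and Tataru for $d=2$; see \cite{GJT} for both.

We know of no earlier result at the critical regularity on a curved $(3+1)$-dimensional spacetime without symmetry. The uniqueness statement appears to be new even for $G=G_0$: Masmoudi and Planchon \cite{MP} proved unconditional uniqueness for $d\geq4$. Our global result does not cover large or long-range perturbations of the metric, and we do not treat $d=2$.

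The obstacle in dimension three is the failure of the $L^2_tL^\infty_x$ Strichartz estimate \cite{KM,Mon}. Once the potential is quadratic, that estimate is needed only to bound the product of a low-frequency and a high-frequency wave in $L^2_{t,x}$. We prove this product bound directly, for variable coefficients and without logarithmic loss, in a form that allows the high-frequency wave to jump many times (Proposition~\ref{pr:waves}). No null form estimate is used.

{\bf Outline.} Section~\ref{s:spaces} fixes the class of metrics and the function spaces, which are built on the $U^p$ and $V^p$ spaces of Koch and Tataru, see \cite{HHK}. In Section~\ref{s:gauge} we make the potential quadratic, following the strategy of \cite{RS}. In place of the Coulomb gauge we use parallel transport along a mollification of $u$. This is a variant of Tao's microlocal and caloric gauges \cite{Tao,Tao04}, see also \cite{ST}. Section~\ref{s:apriori} contains the proof of Theorem~\ref{th:main} and Section~\ref{s:wp} the proofs of the corollaries. For uniqueness we use the Alekseev--Gr\"obner formula, much as Bressan \cite{Bre} uses error formulas for conservation laws.

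The appendices prove Proposition~\ref{pr:waves}. The flat estimate for free waves is due to Klainerman and Machedon \cite{KM,KM96}, and related flat estimates in $U^p$ spaces are in \cite{Can,CH}. Freezing variables in a parametrix goes back to Sogge \cite{Sog93}. The gluing of local and flat estimates through local energy decay is taken from Smith and Sogge \cite{SmS}.

{\bf Notation:} We write $X=(t,x)$, $\partial=(\partial_t,\nabla)$ and $\Box=\partial_t^2-\Delta$. Repeated Greek indices are summed from $0$ to $3$. We put $L^pL^q=L^p_tL^q_x$, $\Hs^\sigma=\dot H^\sigma\times\dot H^{\sigma-1}$, $\tau_yf(t,x)=f(t,x-y)$ and $\varphi_h=h^{-3}\varphi(\cdot/h)$. The spatial Littlewood--Paley projection $P_k$ has its symbol supported in $2^{k-1}\le|\xi|\le2^{k+1}$, and a function \emph{has frequency $2^k$} if its spatial Fourier transform is supported there. The nearest point projection onto $\N$ is $\Pi$. By Sobolev embedding, interpolation and duality,
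\begin{equation}\label{eq:mult}
\begin{aligned}
\|af\|_{\dot H^s}&\aleq(\|a\|_{L^\infty}+\|\nabla a\|_{L^3})\|f\|_{\dot H^s},&&|s|\le1,\\
\|af\|_{\dot H^{s-1}}&\aleq\|a\|_{L^3}\|f\|_{\dot H^s},&&0\le s\le1.
\end{aligned}
\end{equation}

\section{Conditions on the metric and function spaces}\label{s:spaces}

\begin{defin}[Admissible metric]\label{def:adm}
A smooth symmetric $G$ on $\R^{1+3}$ is \emph{admissible} if $G=G_0$ for $|x|\geq10$ and $\|G-G_0\|_{C^K(\R^{1+3})}\le\delta$. Here $K$ is a large and $\delta$ a small absolute constant.
\end{defin}

In particular the speed of propagation is at most $2$. We need two choices of lower-order terms. Either $B^\alpha=0$, or $v=(v_0,\dots,v_3)$ and $(B^\alpha v)_\beta=\partial_\beta G^{\alpha\gamma}v_\gamma$. For each choice consider the linear system and its adjoint, together with their momenta:
\begin{align}
\partial_\alpha(G^{\alpha\beta}\partial_\beta v+B^\alpha v)&=0,&p&=G^{0\beta}\partial_\beta v+B^0v,\label{eq:lin}\\
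\partial_\alpha(G^{\alpha\beta}\partial_\beta z)-(B^\alpha)^T\partial_\alpha z&=0,&q&=G^{0\beta}\partial_\beta z.\label{eq:adj}
\end{align}
The form $\int(p\cdot z-v\cdot q)\,dx$ is conserved. We write \eqref{eq:lin} as $\partial_t\mathbf v=\mathcal L(t)\mathbf v$ for $\mathbf v=(v,p)$.

\begin{defin}[Waves]
Let $\sigma\in[\frac14,\frac34]$, and take a solution $(v,p)$ of \eqref{eq:lin} or $(z,q)$ of \eqref{eq:adj} whose data at $t=0$ have norm at most $1$ in $\Hs^\sigma$. A scalar component of $v$ or $z$ is a \emph{wave of order $\sigma$}. A scalar component of $p$ or $q$ is a \emph{wave of order $\sigma-1$}. An \emph{$r$-step wave of order $s$} is a finite sum
\[
W=\sum_Jc_J1_J(t)w_J,\qquad\sum_J|c_J|^r\le1,
\]
where the $J$ are disjoint intervals and the $w_J$ are waves of order $s$.
\end{defin}

The following is proved in the appendices.

\begin{proposition}\label{pr:waves}
The flows of \eqref{eq:lin} and \eqref{eq:adj} between any two times are uniformly bounded on $\Hs^\sigma$ for $\sigma\in[\frac14,\frac34]$. There is an absolute constant $M$ such that the following holds. If $W$ is a $\frac{12}5$-step wave of order $s$, $w$ is a wave of order $\sigma>0$, $k\le l$ and $y\in\R^3$, then
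\begin{align}
\|P_lW\|_{L^\infty L^2}+2^{-5l/6}\|P_lW\|_{L^{12/5}L^{12}}&\aleq2^{-sl},\label{eq:str}\\
\|(\tau_yP_kw)\,P_lW\|_{L^2_{t,x}}&\aleq\jb{2^ky}^M2^{(1-\sigma)k}2^{-sl}.\label{eq:bil}
\end{align}
\end{proposition}

Let $\mathcal W_k$ be the set of all functions $\jb{2^ky}^{-M}2^{(\sigma-1)k}\tau_yP_kw$, where $y\in\R^3$ and $w$ is a wave of some order $\sigma>0$. Define
\begin{align*}
\|f\|_{Y_l}&=\|f\|_{L^\infty L^2}+2^{-5l/6}\|f\|_{L^{12/5}L^{12}}+\sup_{k\le l}\ \sup_{\omega\in\mathcal W_k}\|\omega f\|_{L^2_{t,x}},\\
\|f\|_{X_k}&=\|f\|_{Y_k}+\sup\big\{2^{-k}\jb{2^ky}^{-M}\|(\tau_yf)f'\|_{L^2_{t,x}}:\ y\in\R^3,\ l\geq k,\ \|f'\|_{Y_l}\le1\big\},\\
\|f\|_{Z_j}&=\sup\Big\{\Big|\iint fz\Big|:\ z\text{ has frequency }2^j,\ \|z\|_{Y_j}\le1\Big\},
\end{align*}
and
\[
\|f\|_{X^s}^2=\sum_k2^{2sk}\|P_kf\|_{X_k}^2,\quad
\|f\|_{Y^s}^2=\sum_k2^{2sk}\|P_kf\|_{Y_k}^2,\quad
\|f\|_{Z^s}^2=\sum_j2^{2sj}\|f\|_{Z_j}^2.
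\]
Functions on a time interval are extended by zero. For a step wave $W$ of order $s$, Proposition~\ref{pr:waves} and the definition of $Y_l$ give
\begin{equation}\label{eq:steps}
\|P_kW\|_{Y_k}\aleq2^{-sk}\ \text{ if }r=\tfrac{12}5,
\qquad
\|P_kW\|_{X_k}\aleq2^{-sk}\ \text{ if }r=2\text{ and }s>0.
\end{equation}

\begin{lemma}\label{la:basic}
Let $\sigma\in[\frac12,\frac23]$.
\begin{enumerate}
\item[(i)] If $\frac1p+\frac1q=\frac12$ and $p\geq\frac{12}5$, then $\|f\|_{L^pL^q}\aleq2^{2k/p}\|f\|_{Y_k}$. Moreover
\[
\|f\|_{L^{2/\sigma}L^{2/(1-\sigma)}}\aleq\|f\|_{Y^\sigma},\qquad\|Vf\|_{Z^{\sigma-1}}\aleq\|V\|_{L^2_{t,x}}\|f\|_{Y^\sigma}.
\]
\item[(ii)] $\|\nabla f\|_{Y^{s-1}}\aleq\|f\|_{Y^s}$ and $\|\nabla f\|_{Z^{s-1}}\aleq\|f\|_{Z^s}$.
\item[(iii)] If $f$ is smooth with compact support in $x$, then its $X^\sigma$ and $Y^{\sigma-1}$ norms on a compact interval $J$ are finite. They depend continuously on $J$, and the first tends to a quantity comparable to $\|f(t_0)\|_{\dot H^\sigma}$ as $J$ shrinks to $t_0$.
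\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in (i) is interpolation, and the second follows by the Littlewood--Paley inequality. By the dual of that inequality, the dual space of $L^{2/(1-\sigma)}L^{2/\sigma}$ embeds into $Z^{\sigma-1}$. H\"older's inequality places $Vf$ in this dual space.

For (ii), the definition of $\mathcal W_k$ gives $\|\tau_yf\|_{Y_l}\aleq\jb{2^ly}^M\|f\|_{Y_l}$. At frequency $2^l$ the operator $2^{-l}\nabla$ is a convolution with a Schwartz kernel of scale $2^{-l}$, so it is bounded on $Y_l$.

For (iii), note that $\|\omega\|_{L^\infty}\aleq2^{k/2}$ for $\omega\in\mathcal W_k$. By Bernstein's inequality, all terms of $\|1_JP_kf\|_{X_k}$ except the $L^\infty L^2$ norm are bounded by
\[
C\big((2^k|J|)^{1/2}+(2^k|J|)^{5/12}\big)\|P_kf\|_{L^\infty L^2}.
\]
The claims follow by dominated convergence.
\end{proof}

For a Hilbert space $H$, let $U^r$ be the space of $\ell^1$-combinations of step functions $\sum1_Jg_J$ with $\sum\|g_J\|_H^r\le1$. Let $V^2$ be the space of right-continuous $H$-valued functions, normed by the supremum plus the $2$-variation. We use two facts from \cite[Section 2]{HHK}:
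\begin{equation}\label{eq:UV}
V^2\subset U^r\ \ (r>2),\qquad
\Big\|\int_{t_0}^tg\Big\|_{U^2(I)}\aleq\sup_{\|z\|_{V^2}\le1}\Big|\int_I\langle g,z\rangle\,dt\Big|\quad\text{for }g\in L^1(I;H).
\end{equation}

\begin{proposition}\label{pr:linear}
Let $\sigma\in[\frac12,\frac23]$, let $I\ni t_0$ be compact, and let $\mathbf v=(v,p)$ be smooth with compact support in $x$. If $\partial_t\mathbf v=\mathcal L\mathbf v+(f_1,f_2)$ on $I$, then
\[
\|v\|_{X^\sigma}+\|p\|_{Y^{\sigma-1}}\aleq\|\mathbf v(t_0)\|_{\Hs^\sigma}+\|f_1\|_{Z^\sigma}+\|f_2\|_{Z^{\sigma-1}}.
\]
\end{proposition}

\begin{proof}
Write $\mathbf v=\sum_j\mathbf v^j$, where $\mathbf v^j=(v^j,p^j)$ has data $P_j\mathbf v(t_0)$ and source $P_j(f_1,f_2)$. Put
\[
b_j=\|P_j\mathbf v(t_0)\|_{\Hs^\sigma}+2^{\sigma j}\|f_1\|_{Z_j}+2^{(\sigma-1)j}\|f_2\|_{Z_j},\qquad\sigma'=\sigma\pm\tfrac1{12}.
\]
Let $S(t)$ be the flow of \eqref{eq:lin} from $t_0$ to $t$. The conserved form identifies the dual of $\Hs^{\sigma'}$ with $\Hs^{1-\sigma'}$. So Duhamel's formula and \eqref{eq:UV} give
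\[
\|S^{-1}\mathbf v^j\|_{U^2(I;\Hs^{\sigma'})}\aleq\|P_j\mathbf v(t_0)\|_{\Hs^{\sigma'}}+\sup\Big|\iint(f_2\cdot P_jz-f_1\cdot P_jq)\Big|,
\]
where the components of $z$ and $q$ range over $\frac{12}5$-step waves of orders $1-\sigma'$ and $-\sigma'$. By \eqref{eq:steps} the right-hand side is $\aleq2^{(\sigma'-\sigma)j}b_j$.

Hence the components of $v^j$ and $p^j$ are $\ell^1$-combinations, of this total mass, of $2$-step waves of orders $\sigma'$ and $\sigma'-1$. Apply \eqref{eq:steps} again, choosing the sign in $\sigma'$ to be that of $k-j$:
\[
2^{\sigma k}\|P_kv^j\|_{X_k}+2^{(\sigma-1)k}\|P_kp^j\|_{Y_k}\aleq2^{-|j-k|/12}b_j.
\]
Young's inequality for sequences finishes the proof.
\end{proof}

\section{Gauge estimates}\label{s:gauge}

The antisymmetric potential defines a metric connection $\D_\alpha=\partial_\alpha-\Omega_\alpha$ on $\R^n$. This makes sense for any smooth map $u$ into $\N$, depending on any number of variables. On tangent fields $\D_\alpha=\pi(u)\partial_\alpha$. Since $\Omega$ is pulled back from $\N$, we have
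\begin{equation}\label{eq:curv}
\D_\alpha\partial_\beta u=\D_\beta\partial_\alpha u,\qquad[\D_\alpha,\D_\beta]=\mathcal R(u)(\partial_\alpha u,\partial_\beta u),
\end{equation}
with a smooth matrix-valued two-form $\mathcal R$ on $\N$. The second identity plays the role of the curl condition in \cite{RS}.

In this section $I$ is compact, $u:I\times\R^3\to\N$ is smooth and equal to $y_0$ outside a compact set, and $\|\partial u\|_{L^\infty L^3}\le\eps\ll1$. Fix a real Schwartz function $\rho$ with $\int\rho=1$ and $\hat\rho$ supported in the unit ball. Put
\[
m_h=\sum_\varphi|\varphi_h*\partial u|,
\]
where $\varphi$ runs through $\rho$, the functions $x_j\rho$, and their first derivatives. If $\mathcal M$ denotes the Hardy--Littlewood maximal operator in $x$, then
\begin{equation}\label{eq:mh}
m_h\aleq\min\{\eps h^{-1},\mathcal M(\partial u)\}.
\end{equation}

\begin{lemma}\label{la:gauge}
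There is a smooth $U:I\times\R^3\to SO(n)$, with $U(t)$ depending only on $u(t)$, such that $A_\alpha:=U^T\D_\alpha U$ satisfies
\begin{equation}\label{eq:Ah}
A=\int_0^\infty A^h\,dh,\qquad|A^h|+h|\nabla A^h|\aleq m_h^2.
\end{equation}
Moreover $|A|\aleq\eps\mathcal M(\partial u)$ and $|\nabla U|\aleq\mathcal M(\partial u)$.
\end{lemma}

\begin{proof}
By Poincar\'e's inequality, $\rho_h*u$ is within $C\eps$ of $\N$. So $u^h=\Pi(\rho_h*u)$ is a smooth map of $(h,t,x)$ into $\N$, with $u^0=u$. Since $\partial_h(\rho_h*u)=-\sum_j(x_j\rho)_h*\partial_ju$, we have
\[
|\partial_hu^h|+|\partial u^h|+h|\nabla\partial_hu^h|+h|\nabla\partial u^h|\aleq m_h.
\]
As $h\to\infty$, all $X$-derivatives of $u^h-y_0$ are $O(h^{-3})$ and those of $\partial_hu^h$ are $O(h^{-4})$, with constants depending on $u$.

We use the connection $\D$ of the map $u^h$. Solve $\D_hU(h)=0$ with $U(\infty)=\mathrm{Id}$. Antisymmetry gives $U(h)\in SO(n)$. The matrices $A_\alpha(h)=U(h)^T\D_\alpha U(h)$ vanish at $h=\infty$, and by \eqref{eq:curv}
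\[
-A_\alpha^h:=\partial_hA_\alpha(h)=U(h)^T\,\mathcal R(u^h)(\partial_hu^h,\partial_\alpha u^h)\,U(h).
\]
Thus $|A^h|\aleq m_h^2$. By \eqref{eq:mh} we get $|A(h)|\aleq\eps^2/h$, and so $|\nabla U(h)|\aleq m_h+|A(h)|\aleq\eps/h$. This gives the bound for $\nabla A^h$.

Set $U=U(0)$. Integrating the square of \eqref{eq:mh} in $h$ gives $|A|\aleq\eps\mathcal M(\partial u)$. Finally, $\partial_\alpha U=\Omega_\alpha U+UA_\alpha$.
\end{proof}

We write
\[
\psi_\alpha=U^T\partial_\alpha u,\qquad D_\alpha=\partial_\alpha+A_\alpha=U^T\D_\alpha U.
\]
For the rest of this section assume also that $\|\psi\|_{X^{1/2}}\le\eps$. Put $x_j=2^{j/2}\|P_j\psi\|_{X_j}$ and $c_k=\sum_j2^{-|j-k|/2}x_j$, so that $\sum c_k^2\aleq\eps^2$.

\begin{lemma}\label{la:mh}
For $2^{-k}\le h<2^{1-k}$ and $l\geq k+5$,
\begin{gather}
\|m_h\|_{L^{24/7}L^{24/5}}\aleq\eps h^{-1/12},\qquad\|m_h\|_{L^{24/7}L^\infty}\aleq\eps h^{-17/24},\label{eq:mhstr}\\
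\|m_hf\|_{L^2_{t,x}}\aleq h^{-1/2}c_k\|f\|_{Y_l}.\label{eq:mhbil}
\end{gather}
Moreover
\begin{equation}\label{eq:AL}
\|A\|_{L^4_{t,x}}+\|A\|_{L^2(I\times B_{10})}\aleq\eps^2.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{la:basic}, $\|\partial u\|_{L^4_{t,x}}=\|\psi\|_{L^4_{t,x}}\aleq\eps$. Lemma~\ref{la:gauge} then gives $\|A\|_{L^4_{t,x}}\aleq\eps^2$ and $\|\nabla U\|_{L^4_{t,x}}\aleq\eps$. Also $\|m_h\|_{L^4_{t,x}}\aleq\eps$ and $\|m_h\|_{L^4L^\infty}\aleq\eps h^{-3/4}$. Using the first bound for $h\le1$ and the second for $h\geq1$ in \eqref{eq:Ah}, we obtain \eqref{eq:AL}.

By considering Fourier supports,
\[
\varphi_h*\partial u=\sum_{j\le k+5}\varphi_h*(UP_j\psi)+e_h,\qquad e_h=\sum_{j>k+5}\varphi_h*\big((P_{>j-4}U)P_j\psi\big).
\]
The terms of the first sum are bounded pointwise by $\int|\varphi_h(y)||\tau_yP_j\psi|\,dy$. We have
\[
\|P_j\psi\|_{L^{24/7}L^{24/5}}\aleq2^{j/12}x_j,\qquad
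\|(\tau_yP_j\psi)f\|_{L^2_{t,x}}\le\jb{2^jy}^M2^{j/2}x_j\|f\|_{Y_l}.
\]
So the first sum obeys \eqref{eq:mhbil} and the first bound in \eqref{eq:mhstr}.

For $e_h$ we use $\|P_{>j-4}U\|_{L^4_{t,x}}\aleq\eps2^{-j}$ and $\|P_j\psi\|_{L^4_{t,x}}\aleq x_j$, which give $\|e_h\|_{L^2_{t,x}}\aleq hc_k$. Since $U$ is bounded, also $\|e_h\|_{L^\infty L^2}\aleq h^{1/2}c_k$. Interpolation and Bernstein's inequality yield
\[
\|e_h\|_{L^pL^q}\aleq h^{\frac1p+\frac3q-1}c_k\qquad\text{for }p,q\geq2.
\]
The choices $(p,q)=(\frac{24}7,\frac{24}5)$ and $(2,\infty)$ give the two bounds for $e_h$. The second bound in \eqref{eq:mhstr} follows from the first by Bernstein's inequality.
\end{proof}

The next estimate shows that the new potential is perturbative.

\begin{proposition}\label{pr:A}
Let $a$ be constant for $|x|\geq10$, with $|a|+|\nabla a|\aleq1$. Then for $|s|<\frac56$
\[
\|aAf\|_{Z^s}\aleq_s\eps^2\|f\|_{Y^s}.
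\]
\end{proposition}

\begin{proof}
By Schur's test it suffices to prove
\begin{equation}\label{eq:tri}
\Big|\iint aA\,ff'\Big|\aleq\eps^22^{-\frac56(l-k)}\|f\|_{Y_k}\|f'\|_{Y_l}
\end{equation}
for $k\le l$ and scalar $f,f'$ of frequencies $2^k,2^l$. Let $E=L^{12/7}L^{12/5}$. By H\"older's inequality,
\begin{equation}\label{eq:hol}
\iint|Fff'|\le\|F\|_E\|f\|_{L^{12/5}L^{12}}\|f'\|_{L^\infty L^2}\le2^{5k/6}\|F\|_E\|f\|_{Y_k}\|f'\|_{Y_l}.
\end{equation}
From \eqref{eq:Ah} and \eqref{eq:mhstr} we get
\[
\|aA^h\|_E\aleq\eps^2h^{-1/6},\qquad\|\nabla(aA^h)\|_E\aleq\eps^2h^{-7/6}.
\]
For the term $(\nabla a)A^h$ with $h\geq1$ we used here that $\nabla a$ is supported in $B_{10}$, together with the second bound in \eqref{eq:mhstr}.

If $l\geq k+5$, only $P_{>l-4}(aA)$ contributes to \eqref{eq:tri}, and
\[
\|P_{>l-4}(aA)\|_E\aleq\eps^2\int_0^\infty\min\{h^{-1/6},2^{-l}h^{-7/6}\}\,dh\aleq\eps^22^{-5l/6}.
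\]
So \eqref{eq:hol} gives \eqref{eq:tri}.

If $l<k+5$, we use \eqref{eq:hol} for the part $h<2^{6-k}$ of $A$. By \eqref{eq:mhbil}, the remaining part contributes at most a constant times
\[
\int_{2^{6-k}}^\infty\|m_hf\|_{L^2_{t,x}}\|m_hf'\|_{L^2_{t,x}}\,dh\aleq\sum_{j\le k-5}c_j^2\,\|f\|_{Y_k}\|f'\|_{Y_l}.\qedhere
\]
\end{proof}

\section{A priori estimates: Proof of Theorem~\ref{th:main}}\label{s:apriori}

Equation \eqref{eq:wm} reads $\D_\alpha(G^{\alpha\beta}\partial_\beta u)=0$. By \eqref{eq:curv},
\begin{equation}\label{eq:diff}
\D_\alpha\big(G^{\alpha\gamma}\D_\gamma\partial_\beta u+\partial_\beta G^{\alpha\gamma}\partial_\gamma u\big)=\D_\alpha\D_\beta(G^{\alpha\gamma}\partial_\gamma u)=G^{\alpha\gamma}\mathcal R(u)(\partial_\alpha u,\partial_\beta u)\partial_\gamma u.
\end{equation}
In the same way the Jacobi equation is
\[
\D_\alpha(G^{\alpha\gamma}\D_\gamma v)=G^{\alpha\gamma}\mathcal R(u)(\partial_\alpha u,v)\partial_\gamma u.
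\]
Hence both $\psi$ and $U^Tv$ solve a system
\begin{equation}\label{eq:cov}
D_\alpha(G^{\alpha\beta}D_\beta v+B^\alpha v)=Vv,\qquad|V|\aleq|\partial u|^2,
\end{equation}
with $B$ as in Section~\ref{s:spaces}.

\begin{proposition}\label{pr:cov}
There is $\eps_1>0$ such that the following holds if $\|\partial u\|_{L^\infty L^3}+\|\psi\|_{X^{1/2}}\le\eps_1$ on a compact interval $I\ni t_0$. Let $v$ be a smooth solution of \eqref{eq:cov} with compact support in $x$, and put $p=G^{0\beta}D_\beta v+B^0v$. Then for $\sigma\in[\frac12,\frac23]$
\[
\|v\|_{X^\sigma}+\|p\|_{Y^{\sigma-1}}\aleq\|(v,p)(t_0)\|_{\Hs^\sigma}.
\]
\end{proposition}

\begin{proof}
Solve the definition of $p$ for $D_0v$ and insert the result into \eqref{eq:cov}. This gives $\partial_t(v,p)=\mathcal L(v,p)+(f_1,f_2)$, where schematically
\[
f_1=aAv,\qquad f_2=\nabla(aAv)+aAp+aA\nabla v+(bA+aAA+V)v.
\]
The coefficients $a$ are smooth functions of $G$, and the coefficients $b$ are bounded and supported in $|x|\le10$. By \eqref{eq:AL},
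\[
\|bA+aAA+V\|_{L^2_{t,x}}\aleq\eps_1^2.
\]
Lemma~\ref{la:basic} and Proposition~\ref{pr:A}, with $s=\sigma$ and $s=\sigma-1$, now show that
\[
\|f_1\|_{Z^\sigma}+\|f_2\|_{Z^{\sigma-1}}\aleq\eps_1^2\big(\|v\|_{Y^\sigma}+\|p\|_{Y^{\sigma-1}}\big).
\]
The right-hand side is finite, so it can be absorbed in Proposition~\ref{pr:linear}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume that $I$ is compact. At each time at which $\|\partial u\|_{L^3}$ is small, Lemma~\ref{la:gauge} gives $\|A\|_{L^3}+\|\nabla U\|_{L^3}\aleq1$. By \eqref{eq:mult}, multiplication by $U$ and by $U^T$ is then bounded on $\dot H^s$ for $|s|\le1$.

For $v=\psi$ the momentum is $p_\beta=D_\beta(G^{0\gamma}\psi_\gamma)$. By the equation, $p_0=-\sum_{j=1}^3D_j(G^{j\gamma}\psi_\gamma)$, so $p$ involves only spatial derivatives of $\psi$. Thus \eqref{eq:mult} gives
\[
\|(\psi,p)(t_0)\|_{\Hs^\sigma}\aleq\|\partial u(t_0)\|_{\dot H^\sigma}.
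\]
On any subinterval containing $t_0$ on which the hypothesis of Proposition~\ref{pr:cov} holds, we conclude that
\[
\|\partial u\|_{L^\infty L^3}+\|\psi\|_{X^{1/2}}\le C\eps\le\eps_1/2,
\]
provided $\eps$ is small. By Lemma~\ref{la:basic}(iii) and a continuity argument, the hypothesis holds on all of $I$. Proposition~\ref{pr:cov} and Lemma~\ref{la:basic}(i) now give \eqref{eq:main}.

For a Jacobi field $v$, apply Proposition~\ref{pr:cov} to $U^Tv$ with $\sigma=\frac12$. By \eqref{eq:mult}, the $\Hs^{1/2}$ norms of $(U^Tv,U^TG^{0\beta}\D_\beta v)$ and $(v,\partial_tv)$ are comparable at each time. This proves \eqref{eq:jac}.
\end{proof}

\section{Wellposedness: Proof of Corollaries~\ref{co:global} and \ref{co:local}}\label{s:wp}

We write $u[t]=(u,\partial_tu)(t)$. We use the classical theory of semilinear wave systems, see e.g.\ \cite{SS98}. Smooth data that are constant outside a compact set have a unique local classical solution. It depends smoothly on the data and on the initial time, and it can be continued as long as $\partial u$ stays bounded. Fix an even mollifier $0\le\theta\in C_c^\infty(B_1)$ with $\int\theta=1$.

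\subsection{Global existence for smooth data}\label{ss:smooth}

Let $G$ be admissible, and let $u$ be a classical solution on a bounded interval with small data as in Theorem~\ref{th:main}. Put $\Psi=\partial u$. By \eqref{eq:main} with $\sigma=\frac23$ we have $\Psi\in L^3L^6$.

Let $\mathcal E=\sum_{i\le2}\|\D^i\Psi\|_{L^2_x}$. Kato's inequality and Sobolev embedding give
\[
\|\Psi\|_{L^6}+\|\D\Psi\|_{L^6}+\|\Psi\|_{L^\infty}\aleq\mathcal E.
\]
Apply the covariant energy identity to \eqref{eq:diff} and to its first covariant derivatives. The connection is metric and its curvature is $O(|\Psi|^2)$. So, apart from linear terms, the sources are bounded by $|\Psi|^3+|\Psi|^2|\D\Psi|+|\Psi|^4$. Their $L^2_x$ norm is $\aleq(1+\|\Psi\|_{L^6}^3)\mathcal E$. By Gronwall's lemma $\mathcal E$ stays bounded, and hence so does $\partial u$. The solution is therefore global.

\subsection{Rough data}\label{ss:rough}

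We follow the usual frequency envelope scheme, see \cite{Tat,IT}. Given data as in Corollary~\ref{co:global} and $0<h\le1$, let $u^{(h)}$ be the global classical solution with
\[
u^{(h)}[0]=\big(\Pi(\theta_h*u_0),\ d\Pi(\theta_h*u_0)\,\theta_h*u_1\big).
\]
Put
\[
\gamma(h)=\sum_j\min\{2^jh,(2^jh)^{-1}\}^{1/6}\,\|P_j(\nabla u_0,u_1)\|_{\dot H^{1/2}}.
\]
Then $\sum_k\gamma(2^{-k})^2\aleq\eps^2$. The symbol of $\partial_h\theta_h*$ is $O(|\xi|\min\{|h\xi|,|h\xi|^{-1}\})$. So the chain rule and \eqref{eq:mult} give, at $t=0$,
\[
\|\partial u^{(h)}\|_{\dot H^{1/2}}\aleq\eps,\qquad
\|\partial u^{(h)}\|_{\dot H^{2/3}}\aleq h^{-1/6}\gamma(h),\qquad
\|\partial_hu^{(h)}[t]\|_{\Hs^{1/2}}\aleq\gamma(h).
\]
As $\partial_hu^{(h)}$ is a Jacobi field, Theorem~\ref{th:main} extends these bounds to all $t$. Hence, as $h\to0$, there is a limit $u$ with
\begin{equation}\label{eq:conv}
\sup_t\|u[t]-u^{(h)}[t]\|_{\Hs^{1/2}}\aleq h\gamma(h).
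\end{equation}
By interpolation, $\partial u^{(h)}\to\partial u$ in $L^2_{loc}$. So $u$ is a weak wave map with the given data, and it inherits \eqref{eq:main} for $\sigma=\frac12$. Taking $h=2^{-k}$ in \eqref{eq:conv} and in the $\dot H^{2/3}$ bound, we find
\begin{equation}\label{eq:tail}
\|P_k\partial u\|_{L^\infty_t\dot H^{1/2}}\aleq\gamma(2^{-k}),\qquad k\geq0.
\end{equation}
Together with \eqref{eq:conv} this shows that $\partial u\in C(\R;\dot H^{1/2})$.

Now let a sequence of data, supported in a fixed compact set, converge in $H^{3/2}\times H^{1/2}$. For fixed $h$ the regularized solutions converge smoothly on bounded time intervals. By \eqref{eq:conv} the solutions then converge in $C_t\Hs^{1/2}$. The sequences $(\gamma(2^{-k}))_k$ converge in $\ell^2$, so the high-frequency tails in \eqref{eq:tail} are uniformly small. This proves continuous dependence.

\subsection{Localization}\label{ss:loc}

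In the setting of Corollary~\ref{co:local}, fix a cutoff $\chi$ that equals $1$ on $[-1,1]\times B_8$ and is supported in $[-2,2]\times B_{10}$. The metric $G_0+\chi(X)(G(rX)-G_0)$ is admissible if $r\le r_0$. After rescaling we may therefore assume that $r=1$ and that $G$ is admissible.

To extend maps, choose a smooth $\kappa$ with $0\le\kappa\le\frac14$, $|\nabla\kappa|\le\frac12$, $\kappa=0$ on $B_4$ and $\kappa=\frac14$ outside $B_5$. Choose a cutoff $\chi'\in C_c^\infty(B_6)$ that equals $1$ on $B_5$. Put
\[
Ef(x)=\chi'(x)\int\theta(z)f(x+\kappa(x)z)\,dz,\qquad\Ext f=\Pi\big(y_0+E(f-y_0)\big).
\]
The maps $x\mapsto x+\kappa(x)z$ are diffeomorphisms with uniform bounds. So $E:H^s(B_7)\to H^s(\R^3)$ is bounded for $0\le s\le2$.

Suppose that $f$ is within $C\eps$ of $\N$ and that $\|f-y_0\|_{H^{3/2}(B_7)}\aleq\eps$. By Poincar\'e's inequality, $y_0+E(f-y_0)$ is within $C\eps$ of $\N$ on $B_5$, and within $C\eps$ of $y_0$ elsewhere. So $\Ext f$ is defined. It equals $\Pi(f)$ on $B_4$ and $y_0$ outside $B_6$. By \eqref{eq:mult},
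\begin{equation}\label{eq:ext}
\|\nabla\Ext f\|_{\dot H^{1/2}}\aleq\eps,\qquad\|d\Ext_f(f_1)\|_{\dot H^{1/2}}\aleq\|f_1\|_{H^{1/2}(B_7)}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{co:local}(a)]
Let $y_0\in\N$ be the point nearest to the mean of $u_0$ on $B_8$. Apply Sections~\ref{ss:smooth} and \ref{ss:rough} to the data $(\Ext u_0,d\Ext_{u_0}(u_1))$, and restrict the solution to $[-1,1]\times B_4$.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Corollary~\ref{co:local}(b)]
Rescale as in Section~\ref{ss:loc}, and write $L=\partial_\alpha G^{\alpha\beta}\partial_\beta$. Let $u$ be one of the two solutions, and choose $y_0$ from its data as above. Then $\|u(t)-y_0\|_{H^{3/2}(B_8)}\aleq\eps$ for $t\le T$. For small $h$ put
\[
\phi(t)=\Ext(\theta_h*u(t)),\qquad F_h=L\phi-G^{\alpha\beta}\II(\phi)(\partial_\alpha\phi,\partial_\beta\phi).
\]
The field $F_h$ is tangent along $\phi$. By the equation for $u$, the map $t\mapsto\phi[t]$ is Lipschitz with values in every $C^j$. By \eqref{eq:ext}, $\|\partial\phi(t)\|_{\dot H^{1/2}}\aleq\eps$.

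We claim that $F_h\to0$ in $L^{3/2}([0,T]\times B_4)$ as $h\to0$. Put $Q=G^{\alpha\beta}\II(u)(\partial_\alpha u,\partial_\beta u)\in L^{3/2}$. In the operator $L/G^{00}$ the coefficient of $\partial_t^2$ is $1$, and $\partial u\in L^3$. So Friedrichs' commutator lemma gives $L(\theta_h*u)\to Q$ in $L^{3/2}$. On $B_4$ we have $\phi=\Pi(\theta_h*u)$, hence
\[
L\phi\to d\Pi(u)Q+G^{\alpha\beta}d^2\Pi(u)(\partial_\alpha u,\partial_\beta u)=Q\quad\text{in }L^{3/2}.
\]
The last equality holds because $Q$ is normal and $d^2\Pi=\II$ on tangent vectors. The second term of $F_h$ also tends to $Q$, which proves the claim.

For $s\in[0,T]$ let $w^s$ be the global classical solution with $w^s[s]=\phi[s]$. It depends on $s$ in a Lipschitz manner, and for almost every $s$ the derivative $\zeta^s=\partial_sw^s$ is a Jacobi field along $w^s$. Differentiating $w^s[s]=\phi[s]$ gives
\[
\zeta^s(s)=0,\qquad G^{00}\partial_t\zeta^s(s)=F_h(s).
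\]
Let $s\le\tau\le T$. By finite speed of propagation, $\zeta^s(\tau)$ does not change on $B_1$ if we multiply $F_h(s)$ by a cutoff in $C_c^\infty(B_4)$ that equals $1$ on $B_3$. Now use \eqref{eq:jac} together with $\dot H^{1/2}\subset L^3$ and $L^{3/2}\subset\dot H^{-1/2}$. Since $w^\tau(\tau)=\phi(\tau)$, we obtain
\[
\|\phi(\tau)-w^0(\tau)\|_{L^3(B_1)}\le\int_0^\tau\|\zeta^s(\tau)\|_{L^3(B_1)}\,ds\aleq\int_0^\tau\|F_h(s)\|_{L^{3/2}(B_4)}\,ds\to0.
\]
So on $B_1$ the map $u(\tau)$ is the limit of $w^0(\tau)$ as $h\to0$. But $w^0$ depends only on $h$ and on $u[0]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:global}]
Only uniqueness remains. The set of times at which two solutions with $\partial u\in C(\R;\dot H^{1/2})$ have the same Cauchy data is closed. Let $t_1$ be such a time. Around each point $(t_1,x_0)$, a uniformly bounded affine change of coordinates that preserves the time slices turns $G(t_1,x_0)$ into $G_0$. The radius $r_0$ can be chosen independently of $x_0$.

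For both solutions, the set $\{\partial u(t):|t-t_1|\le1\}$ is compact in $\dot H^{1/2}$. So the smallness condition of Corollary~\ref{co:local}(b) holds for some $r$ independent of $x_0$. Applied in both time directions, that corollary shows that the solutions agree for all times near $t_1$. Hence they agree on $\R$.
\end{proof}

\appendix

\section{Local energy and Strichartz estimates}\label{s:appA}

In both appendices $\sigma\in[\frac14,\frac34]$, and $\mathbf v=(v,p)$ is a solution of \eqref{eq:lin} or \eqref{eq:adj}. By density we may assume that it is smooth. We use three known estimates.

First, let $\tilde\Box=\Box-\sum_{j=1}^3h^{j\alpha}\partial_j\partial_\alpha$, where $h$ is supported in $|x|\le10$ and small in $C^1$. Then on any time interval containing $t_0$,
\begin{equation}\label{eq:LE}
\|\partial f\|_{L^\infty L^2}+\|\jb x^{-1}\partial f\|_{L^2_{t,x}}+\|\jb x^{-2}f\|_{L^2_{t,x}}\aleq\|\partial f(t_0)\|_{L^2}+\|\jb x\tilde\Box f\|_{L^2_{t,x}}.
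\end{equation}
This is the local energy estimate given by the multiplier $C\partial_t+\frac r{1+r}\partial_r+\frac1{1+r}$; see \cite{Ali,MS,MT}.

Second, if $F$ is supported in a fixed ball in $x$, then for every interval $J$
\begin{equation}\label{eq:flatLE}
\Big\|\int_Je^{\pm it|D|}F(t)\,dt\Big\|_{\dot H^{\sigma-1}}\aleq\|F\|_{L^2(J;H^{\sigma-1})}.
\end{equation}
This is the dual of the flat local energy estimate in \cite{SmS}.

Third, we use the flat Strichartz estimate $\|P_le^{\pm it|D|}f\|_{L^{12/5}L^{12}}\aleq2^{5l/6}\|f\|_{L^2}$.

\begin{lemma}\label{la:LE}
Let $\Lambda=\jb D^{\sigma-1}$ and $\chi\in C_c^\infty(\R^3)$. For every $t_0$,
\begin{equation}\label{eq:LEs}
\|\mathbf v\|_{L^\infty_t\Hs^\sigma}+\|\chi\mathbf v\|_{L^2_t(H^\sigma\times H^{\sigma-1})}+\|\jb x^{-2}\Lambda v\|_{L^2_{t,x}}\aleq\|\mathbf v(t_0)\|_{\Hs^\sigma}.
\end{equation}
If $\chi=1$ on $B_{10}$ and $w$ is a wave of order $s$, then
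\begin{equation}\label{eq:V2}
P_l((1-\chi)w)=\sum_\pm e^{\pm it|D|}g_\pm(t),\qquad\|g_\pm\|_{V^2(\R;L^2)}\aleq2^{-sl}.
\end{equation}
\end{lemma}

\begin{proof}
After division by $G^{00}$ the equation reads $\tilde\Box v=b^\alpha\partial_\alpha v+cv$, with coefficients of size $O(\delta)$ supported in $|x|\le10$. So $f=\Lambda v$ solves
\[
\tilde\Box f=\sum_{j=1}^3[\Lambda,h^{j\alpha}]\Lambda^{-1}\partial_j\partial_\alpha f+\Lambda b^\alpha\Lambda^{-1}\partial_\alpha f+\Lambda c\Lambda^{-1}f.
\]
The operators acting here on $\partial f$ and $f$ have order zero, with symbols that are $O(\delta)$ and rapidly decreasing in $x$. So the right-hand side can be absorbed in \eqref{eq:LE}. Since $\|\partial f(t_0)\|_{L^2}\aleq\|\mathbf v(t_0)\|_{\Hs^\sigma}$, this bounds the last two terms of \eqref{eq:LEs}. With Hardy's inequality it also bounds $\chi\mathbf v$ in $L^\infty_t(H^\sigma\times H^{\sigma-1})$.

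If $\chi=1$ on $B_{10}$, then $(1-\chi)p=\partial_t((1-\chi)v)$ and
\begin{equation}\label{eq:F}
\Box((1-\chi)v)=F:=2\nabla\chi\cdot\nabla v+(\Delta\chi)v,\qquad\|F\|_{L^2_tH^{\sigma-1}}\aleq\|\mathbf v(t_0)\|_{\Hs^\sigma}.
\end{equation}
Apply Duhamel's formula to the two half-waves, and use \eqref{eq:flatLE} on each interval of a partition of $\R$. This gives \eqref{eq:V2} and the bound for $(1-\chi)\mathbf v$ in $L^\infty_t\Hs^\sigma$.
\end{proof}

Fix $\tilde\chi\in C_c^\infty$ with $\tilde\chi=1$ on $B_{20}$. For a wave $w$ that belongs to the solution $\mathbf v$, and $\nu\in\mathbb Z$, put $e_\nu=\|\tilde\chi\mathbf v(\nu)\|_{H^\sigma\times H^{\sigma-1}}$. By finite speed of propagation, the energy estimate on unit intervals and \eqref{eq:LEs},
\begin{equation}\label{eq:enu}
\sum_\nu e_\nu^2\aleq1.
\end{equation}

For $|t-\nu|\le2$ the eikonal equation $G^{\alpha\beta}\partial_\alpha\Phi\,\partial_\beta\Phi=0$ with $\Phi|_{t=\nu}=x\cdot\xi$ has two solutions. They are homogeneous of degree one in $\xi$, they satisfy $\Phi_-(X,\xi)=-\Phi_+(X,-\xi)$, and
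\begin{equation}\label{eq:phase}
\Phi_\pm=x\cdot\xi\pm(t-\nu)|\xi|+\Phi^1_\pm,\qquad|\partial_X^\gamma\partial_\xi^\beta\Phi^1_\pm|\aleq\delta|\xi|^{1-|\beta|}.
\end{equation}
Here and below, symbol estimates hold up to an order that is as large as we like if $K$ is large. The phases are the same for all our systems.

We call $b(X,\xi)$ an \emph{amplitude at $2^k$} if it is supported in $2^{k-2}\le|\xi|\le2^{k+2}$ and
\[
|\partial_X^\gamma\partial_\xi^\beta b|\le2^{-k|\beta|}\qquad\text{for }|\beta|+|\gamma|\le10.
\]
It is \emph{localized} if these bounds hold with an additional factor $\jb x^{-2}$. We write $T_bf=\int e^{i\Phi}b\,f(\xi)\,d\xi$, where $\Phi$ is $\Phi_+$ or $\Phi_-$.

\begin{lemma}\label{la:par}
Let $k>0$, let $w$ be a wave of order $s$, and let $\chi\in C_c^\infty(B_{14})$. The following holds for $|t-\nu|\le2$.
\begin{enumerate}
\item[(i)] $P_kw$ is a bounded number of terms $T_bf$ plus a remainder $r$. Here $b$ is an amplitude at $2^k$, $\|f\|_{L^2}\aleq2^{-sk}$ and $\|r\|_{L^\infty_t(L^2\cap L^\infty)}\aleq2^{-5k}$.
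\item[(ii)] The same holds for $\tau_yP_k(\chi w)$, with localized amplitudes and with
\[
\|f\|_{L^2}\aleq\jb{2^ky}^M2^{-sk}e_\nu,\qquad\|r\|_{L^\infty_t(L^2\cap L^\infty)}\aleq2^{-5k}e_\nu.
\]
\item[(iii)] If $b$ is a localized amplitude at $2^k$, then $T_b(t)$ is bounded on $L^2$ and
\[
\|T_b(t)T_b(t')^*\|_{L^1\to L^\infty}\aleq2^{2k}|t-t'|^{-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use Lax's parametrix \cite{Lax}, see also \cite[Chapter VIII]{Tay}. It writes $w$ as a finite sum of integrals $\int e^{i\Phi_\pm}af\,d\xi$ and a remainder whose gradient is bounded in $H^{10}$. The $a$ are symbols of order zero supported in $|\xi|\geq1$, and $\||\xi|^sf\|_{L^2}\aleq\|\mathbf v(\nu)\|_{\Hs^\sigma}$.

By \eqref{eq:phase} and nonstationary phase, the frequencies outside $2^{k-3/2}\le|\xi|\le2^{k+3/2}$ contribute to $P_kw$ only a remainder as in (i). So we may cut off $a$ smoothly to $2^{k-2}\le|\xi|\le2^{k+2}$. If $K_k$ is the kernel of $P_k$, then $\tau_yP_k(e^{i\Phi}a)=e^{i\Phi}b$ with
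\[
b(X,\xi)=\int K_k(z-y)\,e^{i(\Phi(t,x-z,\xi)-\Phi(t,x,\xi))}a(t,x-z,\xi)\,dz.
\]
Each derivative $\partial_X$ or $2^k\partial_\xi$ of the exponential costs at most a factor $C\jb{2^kz}$. This gives (i). For (ii), note that $\chi w$ does not change if the data are replaced by $\tilde\chi\mathbf v(\nu)$, and replace $a$ by $\chi a$.

In (iii) the $L^2$ bound follows by integration by parts in $x$ and Schur's test. The kernel of $T_b(t)T_b(t')^*$ has the phase
\[
(x-x')\cdot\xi\pm(t-t')|\xi|+O(\delta|X-X'||\xi|).
\]
It is nonstationary if $|x-x'|\geq2|t-t'|$. Otherwise its Hessian has a nondegenerate $2\times2$ block of size $2^{-k}|t-t'|$. In both cases the kernel is $O(2^{3k}(2^k|t-t'|)^{-1})$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:str}]
It suffices to consider a single wave $w$. The $L^\infty L^2$ bound is in Lemma~\ref{la:LE}. Let $\chi\in C_c^\infty(B_{11})$ equal $1$ on $B_{10}$. For $(1-\chi)w$ use \eqref{eq:V2}, the embedding $V^2\subset U^{12/5}$ and the flat Strichartz estimate.

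For $\chi w$ and $l\le0$, Bernstein's inequality and \eqref{eq:LEs} give the better bound $2^{11l/4}$ in $L^{12/5}L^{12}$. For $l>0$, Lemma~\ref{la:par}(ii),(iii) and the usual $TT^*$ argument give the bound $2^{(5/6-s)l}e_\nu$ on $[\nu,\nu+1]$. Sum over $\nu$ with \eqref{eq:enu}.
\end{proof}

\section{Bilinear estimates}\label{s:appB}

We first treat two waves without jumps.

\begin{lemma}\label{la:two}
Let $k>0$ and $l\geq k+20$. Let $b$ be a localized amplitude at $2^k$ and $b'$ an amplitude at $2^l$. Then, for any choice of the two phases,
\[
\|T_bf\cdot T_{b'}f'\|_{L^2([\nu,\nu+1]\times\R^3)}\aleq2^k\|f\|_{L^2}\|f'\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Conjugating the factors if necessary, we may assume that both phases are $\Phi=\Phi_+$. Denote the two frequencies by $\xi$ and $\eta$, and put $\zeta=\xi+\eta$. After a finite decomposition of $f'$ we may assume that $\zeta$ lies in a ball $\mathcal B=B(\eta_0,|\eta_0|/50)$ with $|\eta_0|\approx2^l$. Split $f$ according to whether the angle between $\xi$ and $\eta_0$ is larger than $\pi/4$ or not. In each case we introduce coordinates $(\zeta,\kappa,\varsigma)$ for $(\xi,\eta)$, with $\kappa\in\R$ and $\varsigma$ two-dimensional.

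\emph{Large angle.} Put $\xi=\kappa\varsigma$ with $\varsigma\in\mathbb S^2$ and $2^{k-2}\le\kappa\le2^{k+2}$. The Jacobian is $\mathcal J=\kappa^2$.

\emph{Small angle.} Choose a smooth orthonormal frame $(\zeta/|\zeta|,e_1(\zeta),e_2(\zeta))$ on $\mathcal B$, homogeneous of degree zero. Write
\[
\xi=r\Big(\cos\vartheta\,\frac\zeta{|\zeta|}+\sin\vartheta\,(\cos\alpha\,e_1+\sin\alpha\,e_2)\Big),\qquad0\le\vartheta\le\frac\pi2.
\]
Put $\kappa=r(1-\cos\vartheta)\in[0,r]$ and $\varsigma=(r,\alpha)$. The Jacobian is $\mathcal J=r$.

In both cases $\int\sup_{\zeta,\kappa}\mathcal J\,d\varsigma\aleq2^{2k}$. For fixed $\varsigma$, the variable $\Xi=(\zeta,\kappa)$ ranges over a convex set. We need two properties of these coordinates.

First, if $H$ is smooth and homogeneous of degree one, then $H(\xi)+H(\eta)$ is Lipschitz in $\Xi$ with constant $\aleq\|H\|_{C^2(\mathbb S^2)}$. Indeed, $|\partial_\zeta\xi|\aleq1$, and the $\kappa$-derivative is $(\nabla H(\xi)-\nabla H(\eta))\cdot\partial_\kappa\xi$. For large angles $|\partial_\kappa\xi|=1$. For small angles $|\partial_\kappa\xi|=1/\sin\vartheta$, while $|\nabla H(\xi)-\nabla H(\eta)|\aleq\vartheta\|H\|_{C^2(\mathbb S^2)}$.

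Second, $\partial_\kappa(|\xi|+|\eta|)\gtrsim1$. For large angles this derivative is $1-\varsigma\cdot\eta/|\eta|$. For small angles it is $|\zeta|/|\eta|$, because $|\eta|^2=(|\zeta|-r)^2+2|\zeta|\kappa$.

By the two properties, $\Xi\mapsto(|\xi|+|\eta|,\zeta)$ is bi-Lipschitz. Put $\Psi(X,\Xi)=\Phi(X,\xi)+\Phi(X,\eta)$ and apply the first property to $H=\partial_X^\gamma\Phi^1_+(X,\cdot)$. By \eqref{eq:phase}, for small $\delta$ and $1\le|\gamma|\le6$,
\[
|\partial_X\Psi(X,\Xi)-\partial_X\Psi(X,\Xi')|\gtrsim|\Xi-\Xi'|,\qquad
|\partial_X^\gamma\Psi(X,\Xi)-\partial_X^\gamma\Psi(X,\Xi')|\aleq|\Xi-\Xi'|.
\]
Insert a smooth time cutoff into $b$, and consider for fixed $\varsigma$ the operator
\[
R_\varsigma g(X)=\int e^{i\Psi(X,\Xi)}b(X,\xi)b'(X,\eta)g(\Xi)\,d\Xi.
\]
Five integrations by parts in $X$ show that the kernel of $R_\varsigma^*R_\varsigma$ is $O(\jb{\Xi-\Xi'}^{-5})$. So $R_\varsigma$ is bounded on $L^2(\R^4)$, uniformly in $\varsigma$. By the inequalities of Minkowski and Cauchy--Schwarz, the norm in the lemma is
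\[
\aleq\int\|\mathcal Jf(\xi)f'(\eta)\|_{L^2(d\Xi)}\,d\varsigma\le\Big(\int\sup\mathcal J\,d\varsigma\Big)^{1/2}\|f\|_{L^2}\|f'\|_{L^2}.\qedhere
\]
\end{proof}

The flat counterpart is the estimate of Klainerman and Machedon \cite{KM,KM96}. For all $j,l\in\mathbb Z$ and any signs,
\begin{equation}\label{eq:KM}
\|P_je^{\pm it|D|}f\cdot P_le^{\pm it|D|}f'\|_{L^2(\R^{1+3})}\aleq2^{\min\{j,l\}}\|f\|_{L^2}\|f'\|_{L^2}.
\end{equation}
It also follows by scaling from Lemma~\ref{la:two} with $G=G_0$ and from the $L^4_{t,x}$ Strichartz estimate.

The next lemma allows the second factor to jump. Its proof uses the binary splitting from the Rademacher--Menshov theorem.

\begin{lemma}\label{la:jump}
Let $T(t):L^2\to L^\infty(\R^3)$ satisfy $\|T(t)T(t')^*\|_{L^1\to L^\infty}\le|t-t'|^{-1}$. Let $J_1,\dots,J_N$ be disjoint intervals, and let $V_1,\dots,V_N$ satisfy
\[
\|V_i\|_{L^\infty L^2}\le1,\qquad\|V_i\,Tf\|_{L^2(J_i\times\R^3)}\le\|f\|_{L^2}\quad\text{for all }f.
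\]
If $\sum|c_i|^3\le1$, then
\[
\Big\|\sum_ic_i1_{J_i}V_i\,Tf\Big\|_{L^2_{t,x}}\aleq\|f\|_{L^2},
\]
with an absolute constant.
\end{lemma}

\begin{proof}
We first show that, if only $|c_i|\le1$ is assumed, the estimate holds with the constant $C(1+\log N)^{1/2}$. Order the intervals from left to right. For $g\in L^2_{t,x}$ put
\[
h_i=\int_{J_i}T(t)^*\big(\overline{c_iV_i}\,g\big)(t)\,dt,\qquad\Gamma(t)=\|g(t)\|_{L^2}.
\]
By hypothesis $\sum\|h_i\|^2\le\|g\|^2_{L^2_{t,x}}$. Let $\mathcal I$ and $\mathcal I'$ be sets of indices with $\mathcal I$ to the left of $\mathcal I'$, and let $J$ and $J'$ be the unions of the corresponding intervals. By the dispersive bound and Hilbert's inequality,
\[
\Big|\Big\langle\sum_{\mathcal I}h_i,\sum_{\mathcal I'}h_{i'}\Big\rangle\Big|\le\int_J\int_{J'}\frac{\Gamma(t)\Gamma(t')}{t'-t}\,dt'\,dt\le\pi\|\Gamma\|_{L^2(J)}\|\Gamma\|_{L^2(J')}.
\]
Repeated halving of $\{1,\dots,N\}$ divides the pairs $i<i'$ into $\lceil\log_2N\rceil$ generations of such blocks $\mathcal I\times\mathcal I'$. Within one generation the sets $\mathcal I\cup\mathcal I'$ are disjoint. Hence
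\[
\Big\|\sum_ih_i\Big\|^2\aleq(1+\log N)\|g\|_{L^2_{t,x}}^2,
\]
and the claim follows by duality.

If $\sum|c_i|^3\le1$, then at most $2^{3j+3}$ indices satisfy $2^{-j-1}<|c_i|\le2^{-j}$. Apply the claim to each of these groups, and use $\sum_{j\geq0}2^{-j}(1+j)^{1/2}<\infty$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:bil}]
If $l<k+20$, the $L^4_{t,x}$ bounds that follow from \eqref{eq:str} suffice. So let $l\geq k+20$. Choose $\chi\in C_c^\infty(B_{11})$ equal to $1$ on $B_{10}$, and $\chi_1\in C_c^\infty(B_{14})$ equal to $1$ on $B_{13}$. Put
\begin{align*}
\phi^{in}&=\tau_yP_k(\chi_1w),&\phi^{ex}&=\tau_yP_k((1-\chi_1)w),\\
V^{in}&=2^{sl}P_l(\chi W),&V^{ex}&=2^{sl}P_l((1-\chi)W),
\end{align*}
and $V=V^{in}+V^{ex}$. We show that each of the three products $\phi^{in}V$, $\phi^{ex}V^{in}$ and $\phi^{ex}V^{ex}$ has $L^2_{t,x}$ norm $\aleq\jb{2^ky}^M2^{(1-\sigma)k}$.

\underline{The product $\phi^{in}V$.} If $k\le0$, then $\|\phi^{in}\|_{L^2L^\infty}\aleq2^{3k}$ by \eqref{eq:LEs} and Bernstein's inequality, while $\|V\|_{L^\infty L^2}\aleq1$.

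Let $k>0$. On $[\nu,\nu+1]$ we represent $\phi^{in}$ by Lemma~\ref{la:par}(ii). Its remainder is estimated in $L^2L^\infty$. For a term $T_bf$ and a single wave $w_J$ of order $s$, Lemma~\ref{la:par}(i) and Lemma~\ref{la:two} give
\[
\|T_bf\cdot2^{sl}P_lw_J\|_{L^2([\nu,\nu+1]\times\R^3)}\aleq2^k\|f\|_{L^2}.
\]
Here the remainder of $P_lw_J$ is handled by $\|T_bf\|_{L^\infty}\aleq2^{3k/2}\|f\|_{L^2}$. By Lemma~\ref{la:par}(iii) we can apply Lemma~\ref{la:jump} to a constant multiple of $2^{-k}T_b$. So the same bound holds with $V$ in place of $2^{sl}P_lw_J$. Thus
\[
\|\phi^{in}V\|_{L^2([\nu,\nu+1]\times\R^3)}\aleq\jb{2^ky}^M2^{(1-\sigma)k}e_\nu,
\]
and we sum over $\nu$ with \eqref{eq:enu}.

\underline{The product $\phi^{ex}V^{in}$.} By \eqref{eq:V2}, the flat Strichartz estimate and Bernstein's inequality,
\[
\|\phi^{ex}\|_{L^4L^\infty}\aleq2^{(5/4-\sigma)k}.
\]
By \eqref{eq:LEs} and $\sum|c_J|^4\le1$ we have $\|\chi W\|_{L^4_tH^s}\aleq1$, and so $\|V^{in}\|_{L^4L^2}\aleq1$. These two bounds suffice if $k\le0$ or $|y|\geq\frac12$, because then $2^{k/4}\aleq\jb{2^ky}$.

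Otherwise we use that $\chi$ and $1-\chi_1$ have separated supports, and that the kernels of $P_k$ and $P_l$ decay rapidly. On $\{|x|\geq12\}$ the $L^4L^2$ norm of $V^{in}$ is $\aleq2^{-l}$. On $\{|x|\le12\}$ the $L^2L^\infty$ norm of $\phi^{ex}$ is $\aleq\|\jb x^{-2}\Lambda w\|_{L^2_{t,x}}\aleq1$. Both contributions are $\aleq2^{(1-\sigma)k}$.

\underline{The product $\phi^{ex}V^{ex}$.} We claim that for all $j\in\mathbb Z$
\begin{equation}\label{eq:flatjump}
\|P_je^{\pm it|D|}f\cdot V^{ex}\|_{L^2_{t,x}}\aleq2^j\|f\|_{L^2}.
\end{equation}
A constant multiple of $T(t)=2^{-j}P_je^{\pm it|D|}$ satisfies the dispersive bound of Lemma~\ref{la:jump}. By \eqref{eq:KM} and that lemma, \eqref{eq:flatjump} holds if $V^{ex}$ is replaced by a $U^3$ step function of free half-waves. By \eqref{eq:V2} and $V^2\subset U^3$, it then holds if $W$ is a single wave. A second application of Lemma~\ref{la:jump} gives \eqref{eq:flatjump} for the step wave $W$.

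By symmetry we consider only $t\geq0$. Let $F$ be as in \eqref{eq:F} for the cutoff $\chi_1$. Put $\ell=\max\{1,2^{-k}\}$ and $I_\nu=[\nu\ell,(\nu+1)\ell)$. Then
\[
(1-\chi_1)w=w^{free}+\sum_{\nu\geq0}w^\nu,\qquad w^\nu(t)=\int_{I_\nu}1_{\{t>t'\}}\frac{\sin((t-t')|D|)}{|D|}F(t')\,dt',
\]
where $w^{free}$ is a free wave with data bounded in $\Hs^\sigma$. Its contribution is covered by \eqref{eq:flatjump}.

Let $Q_k$ be convolution with $(\Delta\varphi)_{2^{-k}}$, where $\varphi\in C_c^\infty(B_1)$ and $\hat\varphi\neq0$ for $|\xi|\le4$. Then $\tau_yP_k$ is an average of the operators $\tau_zQ_k$ against a measure of bounded mass. So it suffices to estimate $\sum_\nu\tau_zQ_kw^\nu\cdot V^{ex}$ uniformly in $z$.

By the strong Huygens principle, $Q_kw^\nu$ is supported in the shell $\big||x|-(t-\nu\ell)\big|\le16\ell$. These shells have bounded overlap, so
\[
\Big\|\sum_\nu\tau_zQ_kw^\nu\cdot V^{ex}\Big\|_{L^2_{t,x}}^2\aleq\sum_\nu\|\tau_zQ_kw^\nu\cdot V^{ex}\|_{L^2_{t,x}}^2.
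\]
The symbol of $Q_k$ is $O(2^{-2|j-k|})$ at frequency $2^j$. Since $F$ has compact support in $x$,
\[
\|P_jF(t')\|_{L^2}\aleq\min\{2^{(1-\sigma)j},2^{3j/2}\}\|F(t')\|_{H^{\sigma-1}}.
\]
Hence \eqref{eq:flatjump} and Minkowski's inequality give
\begin{align*}
\|\tau_zQ_kw^\nu\cdot V^{ex}\|_{L^2_{t,x}}&\aleq\int_{I_\nu}\sum_j\|P_jQ_kF(t')\|_{L^2}\,dt'\\
&\aleq\ell^{1/2}\min\{2^{(1-\sigma)k},2^{3k/2}\}\|F\|_{L^2(I_\nu;H^{\sigma-1})}\\
&\aleq2^{(1-\sigma)k}\|F\|_{L^2(I_\nu;H^{\sigma-1})}.
\end{align*}
Summing the squares over $\nu$ and using \eqref{eq:F} completes the proof of \eqref{eq:bil}, and with it the proof of Proposition~\ref{pr:waves}.
\end{proof}

\end{document}
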